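\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Mb}{\mathbb M}
\newcommand{\E}{\mathbb E}
\newcommand{\PM}{\mathcal P(\Mb)}
\newcommand{\Lap}{\triangle_{\Xi,\epsilon}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\id}{{\bf id}}

\title[Partial Laplacians and shocks]{Which partial Laplacians prevent shocks on the Wasserstein space?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Tracing the Wasserstein Hessian along a family of smooth vector fields gives a partial Laplacian, the generator of a common noise. We study the regularity it gives to the Hamilton--Jacobi equation of a potential mean field game on the torus, without convexity or monotonicity. The solution is always differentiable along the fields and along their first Lie brackets. If these span every tangent space densely and there is individual noise, the equation has a unique global $C^1$ solution, even for Lipschitz terminal data. Longer brackets do not have this effect: for every finite family of fields we construct smooth data for which the master equation develops a shock and the game has two equilibria. For a translation invariant noise with scalar covariance and frequency set $A$, shocks are excluded if and only if every nonzero frequency lies in $A$ or is the sum of two distinct elements of $A$.
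\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
A classical consequence of the Hopf--Cole transformation is that viscosity prevents shocks. On the torus $\Mb=\R^d/\Z^d$, the solution of
\[
\partial_t u+\Delta u-\tfrac12|\nabla u|^2+f=0,\qquad u(T,\cdot)=g,
\]
is continuously differentiable for $t<T$ whenever $f$ and $g$ are Lipschitz. Without the Laplacian, $\nabla u$ may become discontinuous even for smooth data.

In this paper we ask which operators play the same role on the space $\PM$ of probability measures. Chow and Gangbo \cite{CG} introduced the partial Laplacian $\triangle_w$, the trace of the Wasserstein Hessian along the $d$ constant vector fields, in order to regularize equations such as the master equation of mean field games. They studied the linear heat flow and set aside the nonlinear term coming from the Lagrangian. We keep this term, and we take the trace along any finite or countable family $\Xi=(\xi_i)_{i\in I}$ of smooth vector fields:
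\begin{equation}\label{eq:Lap}
\Lap U[m]:=\sum_{i\in I}{\rm Hess}\,U[m](\xi_i,\xi_i)+\epsilon\int_\Mb{\rm div}\bigl(\nabla_wU[m]\bigr)\,dm .
\end{equation}
The sum accounts for a common noise and the integral for an individual noise. Constant fields give the operator $\triangle_{w,\epsilon}$ of \cite{CG}. Our equation is
\begin{equation}\label{eq:HJ}
\partial_tU+\Lap U-\frac12\int_\Mb|\nabla_wU|^2dm+F(t,m)=0,\qquad U(T,\cdot)=G.
\end{equation}
Its natural solution is the value function of a mean field control problem. Where $U$ is smooth, $\mathcal V(t,x,m)=\frac{\delta U}{\delta m}(t,m,x)$ solves the master equation of the game with coupling $\frac{\delta F}{\delta m}$, and $-\nabla_x\mathcal V=-\nabla_wU$ is the equilibrium feedback. A \emph{shock} is a point at which $U(t,\cdot)$ is not differentiable, and a \emph{jump} is the difference of two supergradients at such a point.

The answer is governed by the following subspace of the tangent space at $m$:
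\begin{equation}\label{eq:N}
\cN_m:=\Bigl\{p\in T_m\PM\;\Big|\;\int_\Mb p\cdot\xi_i\,dm=\int_\Mb p\cdot[\xi_i,\xi_j]\,dm=0\quad\forall\, i,j\in I\Bigr\}.
\end{equation}
We prove that for $\epsilon>0$ \emph{every jump at $m$ belongs to $\cN_m$}. If
\begin{equation}\label{eq:B}
\cN_m=\{0\}\qquad\text{for all } m\in\PM,
\end{equation}
then \eqref{eq:HJ} has a unique global $C^1$ solution, $\partial_t+\Lap$ being understood as an infinitesimal generator (Theorem \ref{th:C1}). The terminal datum need only be Lipschitz. No convexity or smallness is assumed. Condition \eqref{eq:B} is purely qualitative, so the noise may be arbitrarily weak and arbitrarily smooth.

By analogy with H\"ormander's theorem \cite{H}, one might expect the longer brackets to help as well. They do not. Suppose $I$ is finite and $m_0$ is not invariant under all the fields. Then \emph{every} nonzero smooth gradient in $\cN_{m_0}$ occurs as a jump, for $G=0$ and some $F$ of class $C^\infty$ (Theorem \ref{th:finite}). The solution we construct is smooth except at a single point, and two different equilibria of the game start from that point. In particular, \emph{no finite family of smooth fields prevents shocks, or restores uniqueness, for all smooth games}. This is so even when the Lie algebra of the family is dense in the space of all vector fields.

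For translation invariant noise the two results combine into an arithmetic criterion. Let $\epsilon>0$. Let the covariance $\sum_i\xi_i(x)\otimes\xi_i(y)$ be a smooth function of $x-y$ times the identity, and let $A\subset\Z^d$ be the support of its Fourier transform. By Theorem \ref{th:sumset}, \emph{equation \eqref{eq:HJ} has a $C^1$ solution for all smooth data if and only if}
\begin{equation}\label{eq:sumset}
\Z^d\setminus\{0\}\subset A\cup\{a+b\;|\;a,b\in A,\ a\neq b\}.
\end{equation}
The amplitudes of the modes play no role. On the circle, the frequencies $\pm1$ modulo $5$ prevent shocks, whereas the frequencies $\pm1$ modulo $6$ do not.

A scaling argument explains where the threshold lies. In time $h$ a bounded control moves the state by $O(h)$. The noise moves it by $h^{k/2}$ along a bracket of length $k$. The first brackets are therefore critical, and cannot be handled by perturbation. Moreover $\PM$ has no Lebesgue measure on which to base subelliptic estimates. In Section \ref{sec:brackets} we instead follow two almost optimal paths, one from each side of a presumed shock. We add a small loop, traversed many times, to the noise which drives one of them. This makes the two paths cross, which semiconcavity forbids. For the converse, in Section \ref{sec:shock} we build a shock surface which is transversal to the noise except at one point. Around it we solve the equation to infinite order in a viscous layer whose width vanishes at that point.

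We do not claim that \eqref{eq:B} yields a Lipschitz gradient or the uniqueness of equilibria, and our positive results concern potential games only. For a general infinite family, our converse requires slightly more than the failure of \eqref{eq:B}; see \eqref{eq:Psi}.

We close with the related literature. Global classical solutions of master equations are known under monotonicity conditions \cite{CDLL,CD,GMMZ}. Without them, equations like \eqref{eq:HJ} are treated in the viscosity sense; see \cite{GMS} and, for state dependent common noise, \cite{BEHZ}. In the absence of common noise the value function is smooth on an open dense set \cite{CS}, and shocks of master equations are studied in \cite{GM}. Common noise is known to restore uniqueness in linear--quadratic games \cite{FT} and in finite state games \cite{BCCD}. In infinite dimension this was achieved by Delarue \cite{D}, with a noise which alters the mean field structure. Delarue and Ouknine \cite{DO} obtained it for one--dimensional games, using the rearranged stochastic heat equation \cite{DH}. That a semiconcave solution of a Bellman equation is regular along the range of the diffusion goes back to Lions \cite{L}; see \cite{FFR,dFFS} for recent versions. These are the closest antecedents of Theorem \ref{th:brackets}, and they do not involve brackets. That small loops in the noise produce a drift along a bracket was observed by McShane \cite{McS}. Our viscous layer is a variant of the matched expansions of Goodman and Xin \cite{GX}, in which the distance to a point replaces the small viscosity.

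\section{Notation and Preliminaries}

\subsection{Notation}
The space $\PM$ is compact for the Wasserstein distance $W_1$. Functions on $\Mb$ are identified with periodic functions on $\R^d$. If $X$ is a random vector in $\R^d$, then $[X]\in\PM$ is the law of its projection onto $\Mb$. The tangent space $T_m\PM$ is the closure of $\nabla C^\infty(\Mb)$ in $L^2(m;\R^d)$. The bracket of two fields is $[\xi,\zeta]=(\nabla\zeta)\xi-(\nabla\xi)\zeta$. Throughout the paper $T>0$, $\epsilon\geq0$, the fields $\xi_i$ are not all zero, and
\[
\sum_{i\in I}\|\xi_i\|_{C^k}^2<\infty\qquad\text{for every }k.
\]

We normalize the flat derivative $\frac{\delta f}{\delta m}(m,x)$ to have zero $m$--mean, as in \cite{CDLL}. An \emph{elementary derivative} is either $\partial_t$ or one of the derivations $f\mapsto\partial_x^\alpha\frac{\delta f}{\delta m}(\cdot,x)$. A function on an open subset of $[0,T]\times\PM$ is \emph{smooth} if all its iterated elementary derivatives exist and are jointly continuous in all their variables. For smooth $f,g$ we have $\nabla_wf=\nabla_x\frac{\delta f}{\delta m}$, and we set
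\[
\partial_\zeta f:=\int_\Mb\zeta\cdot\nabla_wf\,dm,\qquad L_i:=\partial_{\xi_i},\qquad\Gamma(f,g):=\int_\Mb\nabla_wf\cdot\nabla_wg\,dm .
\]
Then $L_iL_j-L_jL_i=\partial_{[\xi_i,\xi_j]}$. We write $Lf=(L_if)_i$ and $L^2f=(L_iL_jf)_{i,j}$, and we measure such arrays in the $\ell^2$ norm.

In \eqref{eq:Lap}, ${\rm Hess}\,f[m](\xi,\xi)$ is the second derivative of $s\mapsto f((\id+s\xi)_\#m)$ at $0$. Hence
\begin{equation}\label{eq:squares}
\Lap=\sum_iL_i^2+L_0,\qquad L_0f:=\int_\Mb\Bigl(\epsilon\,{\rm div}\nabla_wf-\sum_i(\nabla\xi_i)\xi_i\cdot\nabla_wf\Bigr)dm,
\end{equation}
and $L_0$ is a derivation.

\subsection{Preliminaries}
Let $W=(W^i)_{i\in I}$ be the coordinate Brownian motions on $\Omega^0=C([0,T])^I$. Let $\Omega^1=[0,1]\times C([0,T];\R^d)$ carry a uniform label and an independent Brownian motion $B$. Let $\mathcal F^1_t$ be generated by the label and by $B$ up to time $t$. The expectations on $\Omega^0$, on $\Omega^1$ and on their product are $\E^0$, $\E^1$ and $\E$. We set $H=L^2(\Omega^1;\R^d)$, and $H_t\subset H$ is the subspace of $\mathcal F_t^1$--measurable vectors.

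We often use the following fact \cite[Vol.~I, Lemma 5.23]{CD}. If two random vectors on a standard atomless probability space have the same law, then one is a uniform limit of compositions of the other with measure preserving bijections.

We always assume that
\begin{equation}\label{eq:data}
\begin{gathered}
F\text{ is continuous},\qquad F(t,\cdot)\text{ and }G\text{ are $W_1$--Lipschitz, uniformly in }t,\\
F(t,[X+Z])+F(t,[X-Z])-2F(t,[X])\leq C\|Z\|^2\qquad\forall\, t,\ \forall\, X,Z\in H.
\end{gathered}
\end{equation}
Smooth data satisfy \eqref{eq:data}.

A \emph{control} starting at time $t$ is a square integrable process $a$, progressively measurable for $\sigma(W_r-W_t,\ t\le r\le s)\otimes\mathcal F^1_s$. Given $X\in H_t$, the corresponding state solves
\begin{equation}\label{eq:state}
dX_s=a_s\,ds+\sqrt{2\epsilon}\,dB_s+\sqrt2\sum_i\xi_i(X_s)\,dW^i_s,\qquad X_t=X .
\end{equation}
We regard $X_s$ as a random element $\omega^0\mapsto X_s(\omega^0,\cdot)$ of $H_s$. Thus $m_s:=[X_s]$ is the conditional law of the state given $W$. The cost is
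\[
J(t,X,a):=\E\Bigl[\int_t^T\Bigl(\tfrac12|a_s|^2+F(s,m_s)\Bigr)ds+G(m_T)\Bigr].
\]
Consider two pairs $(X,a)$ and $(X',a')$. It\^o's formula for $(\eta+|X_s-X'_s|^2)^{1/2}$, with $\eta\downarrow0$, and Gronwall's lemma give
\begin{equation}\label{eq:L1}
\E|X_s-X_s'|\leq C\Bigl(\E|X-X'|+\E\int_t^s|a_r-a_r'|\,dr\Bigr).
\end{equation}
If $a$, $a'$ and $(X-X')/h$ are bounded, then $X_s-X'_s=O(h)$ in $L^2$ for $s\leq t+h$. Inserting this in \eqref{eq:state} we get
\begin{equation}\label{eq:short}
X_s-X_s'=X-X'+\int_t^s(a_r-a'_r)\,dr+O(h^{3/2})\quad\text{in }L^2,\qquad t\le s\leq t+h.
\end{equation}

Let $(\varphi_s)_{s\geq t}$ be the stochastic flow of \eqref{eq:state} with $a=0$. It consists of smooth diffeomorphisms \cite[Section 4.6]{K}. Its derivatives of orders $1,2,3$ and the matrix $(\nabla\varphi_s)^{-1}$ are bounded on $[t,T]\times\Mb$ by a random variable $Q\geq1$. This variable is independent of $\mathcal F^1_t$, and its moments are bounded uniformly in $t$. By the It\^o--Wentzell formula, \eqref{eq:state} means that $X_s=\varphi_s(Y_s)$ with $\dot Y_s=\nabla\varphi_s(Y_s)^{-1}a_s$. Given $Z\in H_t$ and $0<h\leq T-t$, set on $[t,t+h]$
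\begin{equation}\label{eq:steer}
Y^Z_s:=Y_s+\Bigl(1-\frac{s-t}h\Bigr)Z,\quad X^Z_s:=\varphi_s(Y^Z_s),\quad a^Z_s:=\nabla\varphi_s(Y_s^Z)\Bigl(\dot Y_s-\frac Zh\Bigr).
\end{equation}
The control $a^Z$ steers $X+Z$ along $X^Z$ exactly to $X_{t+h}$.

\begin{lemma}\label{le:value} There are constants $0<\ell\leq K$ such that the following hold.
\begin{enumerate}
\item[(i)] The value $U(t,m):=\inf_aJ(t,X,a)$ depends on $X$ only through $m=[X]$. It is continuous, and $U(t,\cdot)$ is $\ell$--Lipschitz for $W_1$.
\item[(ii)] For $t<s\leq T$,
\begin{equation}\label{eq:DPP}
U(t,[X])=\inf_{|a|\leq K}\E\Bigl[\int_t^s\Bigl(\tfrac12|a_r|^2+F(r,m_r)\Bigr)dr+U(s,m_s)\Bigr].
\end{equation}
\item[(iii)] Set $V(t,X):=U(t,[X])$ for $X\in H$. For every $T'<T$ there is $C$ such that $V(t,\cdot)-C\|\cdot\|^2$ is concave for all $t\leq T'$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{eq:L1}, $J(t,\cdot,a)$ is Lipschitz for the $L^1$ norm, uniformly in $t$ and $a$. It is unchanged when a $\Z^d$--valued vector is added to $X$. It is also unchanged when $X$ and $a$ are composed with a measure preserving bijection of $[0,1]\times C([0,t];\R^d)$, the later increments of $B$ being left untouched. Hence $U$ is well defined. Realizing an optimal coupling on $[0,1]$ gives the Lipschitz bound.

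We first prove \eqref{eq:DPP} without the constraint on $a$. Freezing the path of $W$ on $[t,s]$ turns a control starting at $t$ into one starting at $s$, which gives ``$\geq$''. For ``$\leq$'', partition the separable space $H_s$ into countably many Borel sets of small diameter. Choose on each of them a control which is almost optimal there, and use it after time $s$ when $X_s$ lies in that set.

Now project $a$ onto the ball of radius $K$. This lowers $\frac12|a|^2$ by at least $K(|a|-K)_+$. By \eqref{eq:L1} it raises the other terms by at most $C\,\E\int(|a|-K)_+dr$. So (ii) holds for $K$ large. It implies $|U(t,m)-U(s,m)|\leq C\sqrt{s-t}$, which completes (i).

In (iii) only the joint law of $X$ and of the increment $Z$ matters, so we take $X,Z\in H_t$. Let $|a|\leq K$ and use \eqref{eq:steer} with $h=T-t$. By Taylor's formula,
\begin{gather*}
|X^{\pm Z}_s-X_s|+|a^{\pm Z}_s-a_s|\leq CQ^2|Z|,\\
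|X_s^Z+X_s^{-Z}-2X_s|+|a_s^Z+a_s^{-Z}-2a_s|\leq CQ^2|Z|^2.
\end{gather*}
Thus $|a^Z|^2+|a^{-Z}|^2-2|a|^2\leq CQ^4|Z|^2$. The three terminal states coincide and $Q$ is independent of $Z$. By \eqref{eq:data},
\[
J(t,X+Z,a^Z)+J(t,X-Z,a^{-Z})-2J(t,X,a)\leq C\|Z\|^2 .
\]
Taking the infimum over $a$ proves (iii).
\end{proof}

For $t<T$ we denote by $D^+V(t,X)$ the Fr\'echet superdifferential of $V(t,\cdot)$ at $X$. By Lemma \ref{le:value} it is not empty. It consists of the $P\in H$ such that
\begin{equation}\label{eq:super}
V(t,X+Z)\leq V(t,X)+\langle P,Z\rangle+C\|Z\|^2\qquad\forall\, Z\in H,
\end{equation}
and its elements satisfy $|P|\leq\ell$ a.s. Whether \eqref{eq:super} holds depends only on the joint law of $P$ and of the projection of $X$ onto $\Mb$.

\section{Differentiability along the fields and their brackets}\label{sec:brackets}
Throughout this section, $\epsilon\geq0$ and $\Xi$ are arbitrary.

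\begin{theorem}\label{th:brackets}
Let $t<T$, let $X\in H$, and let $\zeta$ be one of the fields $\xi_i$ or $[\xi_i,\xi_j]$. Then $\tau\mapsto V(t,X+\tau\zeta(X))$ is differentiable at $0$. In particular, $\langle P,\zeta(X)\rangle$ takes the same value for all $P\in D^+V(t,X)$.
\end{theorem}
\begin{proof}
We may assume that $X\in H_0$ and, in the case of a bracket, that $i\ne j$. Set $\alpha:=\zeta(X)$. By semiconcavity, the left derivative $\kappa^+$ and the right derivative $\kappa^-$ exist, and $\kappa^+\geq\kappa^-$. For small $h>0$ and $Z\in H$ define
\[
S_h(Z):=\frac{V(t+h,Z+h\alpha)-V(t+h,Z)}h .
\]
This is bounded by $\ell\|\zeta\|_\infty$. For $\tau>h$, semiconcavity gives
\begin{align*}
S_h(Z)&\leq\tau^{-1}\bigl(V(t+h,Z)-V(t+h,Z-\tau\alpha)\bigr)+C\tau,\\
S_h(Z)&\geq\tau^{-1}\bigl(V(t+h,Z+\tau\alpha)-V(t+h,Z)\bigr)-C\tau .
\end{align*}
We let $(h,Z)\to(0,X)$ and then $\tau\to0$. Since $V$ is continuous,
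\begin{equation}\label{eq:usc}
\kappa^-\leq\liminf_{(h,Z)\to(0,X)}S_h(Z)\leq\limsup_{(h,Z)\to(0,X)}S_h(Z)\leq\kappa^+ .
\end{equation}

(a) \emph{Two paths which keep the extreme slopes.} Let $a^+$ and $a^-$ be $h^2$--optimal in \eqref{eq:DPP}, with $s=t+h$, for the initial data $X-h\alpha$ and $X+h\alpha$ respectively. Let $Z_h^+$ be the state at time $t+h$ obtained from $X-h\alpha$ with $a^+$. Let $Z^-_h$ be the state obtained from $X$ with $a^-$. Both controls are admissible for $X$, so \eqref{eq:DPP} and \eqref{eq:short} yield
\begin{align*}
V(t,X)-V(t,X-h\alpha)&\leq h\,\E^0S_h(Z_h^+)+Ch^{3/2},\\
V(t,X+h\alpha)-V(t,X)&\geq h\,\E^0S_h(Z_h^-)-Ch^{3/2}.
\end{align*}
Hence $\liminf\E^0S_h(Z^+_h)\geq\kappa^+$. On the other hand $\|Z_h^\pm-X\|\to0$ in probability. So $\E^0(S_h(Z_h^+)-\kappa^+)_+\to0$ by \eqref{eq:usc}. The symmetric argument applies to $Z_h^-$, and therefore
\begin{equation}\label{eq:slopes}
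S_h(Z_h^\pm)\to\kappa^\pm\qquad\text{in }L^1(\Omega^0).
\end{equation}

(b) \emph{A shift of the noise.} Fix an integer $n\geq1$ and set $N:=2\pi n$. We define a deterministic path $g=(g^l)_{l\in I}$ which vanishes before $t$ and is constant after $t+h$. For $0\leq s\leq h$, its only nonzero components are
\[
\begin{cases}
g^i_{t+s}=Ns/\sqrt2&\text{if }\zeta=\xi_i,\\[2pt]
g^i_{t+s}=\sqrt h\,\bigl(\cos(Ns/h)-1\bigr),\quad g^j_{t+s}=\sqrt h\,\sin(Ns/h)&\text{if }\zeta=[\xi_i,\xi_j].
\end{cases}
\]
In both cases $\int|\dot g|^2\leq N^2$, uniformly in $h\le1$. By the Cameron--Martin theorem and the Cauchy--Schwarz inequality,
\[
\mathbb P^0(W+g\in E)\leq e^{N^2/2}\,\mathbb P^0(W\in E)^{1/2}
\]
for every Borel set $E$. Set $\tilde Z_h(\omega^0):=Z_h^+(\omega^0+g)$. Since $S_h$ is bounded, \eqref{eq:slopes} implies
\begin{equation}\label{eq:slopes2}
S_h(\tilde Z_h)\to\kappa^+\qquad\text{in }L^1(\Omega^0).
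\end{equation}

(c) \emph{The paths cross.} We claim that
\begin{equation}\label{eq:cross}
\tilde Z_h=Z_h^-+Nh\alpha+he_h,\qquad\limsup_{h\to0}\E|e_h|\leq C_*,
\end{equation}
where $C_*$ does not depend on $n$.

List the fields $\sqrt2\xi_i$ and the constant fields $\sqrt{2\epsilon}\,{\bf e}_1,\dots,\sqrt{2\epsilon}\,{\bf e}_d$ as $(\sigma_\mu)$. Let $\beta^\mu$ be the increments after time $t$ of the corresponding components of $(W,B)$, and set $\tilde\beta=\beta+g$. Then $\tilde Z_h$ is the terminal value of a solution $\tilde X$ of \eqref{eq:state} driven by $\tilde\beta$. Its control $a^+(\omega^0+g,\cdot)$ is adapted and bounded by $K$.

Since $\int|\dot g|\leq N\sqrt h$, we have $\tilde X_s-X=O_n(\sqrt h)$ in every $L^p$. Consequently $\tilde X_s-X-\sum_\mu\sigma_\mu(X)\tilde\beta^\mu_s=O_n(h)$ in $L^2$. Expanding $\sigma_\nu(\tilde X_s)$ to first order and integrating, we obtain
\[
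\tilde Z_h=X+\sum_\mu\sigma_\mu(X)\tilde\beta^\mu_{t+h}+\sum_{\mu,\nu}\bigl((\nabla\sigma_\nu)\sigma_\mu\bigr)(X)\int_t^{t+h}\tilde\beta^\mu\,d\tilde\beta^\nu+\tilde e,
\]
with $\E|\tilde e|\leq(K+\|\zeta\|_\infty)h+C_nh^{3/2}$. The same expansion holds for $Z_h^-$ with $\beta$ in place of $\tilde\beta$. We subtract the two.

If $\zeta=\xi_i$, the first sums differ by $Nh\alpha$ and the second sums by $O_n(h^{3/2})$.

If $\zeta=[\xi_i,\xi_j]$, then $g_{t+h}=0$ and the first sums agree. The second sums differ by terms of two kinds. The mixed terms involve $\int g^\mu d\beta^\nu$ and $\int\beta^\mu dg^\nu=-\int g^\nu d\beta^\mu$. As $|g|\leq2\sqrt h$, their total has $L^2$ norm at most $Ch$, with $C$ independent of $n$. For the remaining terms,
\[
\int g^i\,dg^j=-\int g^j\,dg^i=\frac{Nh}2,\qquad\int g^i\,dg^i=\int g^j\,dg^j=0,
\]
so they add up to $Nh[\xi_i,\xi_j](X)$. This proves \eqref{eq:cross}.

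(d) \emph{Conclusion.} Semiconcavity along the direction $\alpha$ gives
\begin{align*}
V(t+h,\tilde Z_h+h\alpha)-V(t+h,\tilde Z_h-Nh\alpha)&\geq(N+1)h\,S_h(\tilde Z_h)-C_nh^2,\\
V(t+h,Z^-_h+(N+1)h\alpha)-V(t+h,Z_h^-)&\leq(N+1)h\,S_h(Z_h^-)+C_nh^2 .
\end{align*}
By \eqref{eq:cross}, the two left hand sides differ by at most $2\ell h\,\E^1|e_h|$. We subtract, divide by $h$, take expectations and let $h\to0$. By \eqref{eq:slopes} and \eqref{eq:slopes2},
\[
(N+1)(\kappa^+-\kappa^-)\leq2\ell C_* .
\]
Since $n$ is arbitrary, $\kappa^+=\kappa^-$. Finally, \eqref{eq:super} gives $\kappa^-\leq\langle P,\alpha\rangle\leq\kappa^+$ for every $P\in D^+V(t,X)$.
\end{proof}

\begin{remark}
The quadratic form of the cost played no role in this proof. It applies to any control problem for \eqref{eq:state} with bounded drifts and Lipschitz costs whose value function is semiconcave.
\end{remark}

\section{Continuously differentiable solutions}

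\subsection{Supergradients are tangent vectors}
A common noise cannot split an atom. The directions which split mass are handled by the individual noise.

\begin{lemma}\label{le:tangent}
Let $\epsilon>0$, $t<T$, $m=[X]$ and $P\in D^+V(t,X)$. Then $P=p(X)$ for some $p\in T_m\PM$.
\end{lemma}
\begin{proof}
We may assume that $X$ takes its values in $[0,1)^d$.

(a) We show that if $|Z|\leq1$ and $\E^1[Z\,|\,X]=0$, then for small $h>0$
\begin{equation}\label{eq:split}
V(t,X)\leq V(t,X+hZ)+Ch^{3/2}.
\end{equation}
Only the law of $(X,Z)$ matters, so we take $X,Z\in H_0$. Let $a$ be $h^2$--optimal in \eqref{eq:DPP} for $X+hZ$ and $s=t+h$. For $\tau\in[0,1]$ let $X^{(\tau)}$ be the state at time $t+h$ obtained from $X+\tau hZ$ with the control $a$. By \eqref{eq:DPP}, it suffices to prove that $\E^0W_1([X^{(0)}],[X^{(1)}])\leq Ch^{3/2}$. The linearized equation gives $\E|\partial_\tau X^{(\tau)}-hZ|\leq Ch^{3/2}$. By Kantorovich duality it is thus enough to show, uniformly in $\tau$, that
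\begin{equation}\label{eq:TV}
\E^0\sup_{b\in C(\Mb;\R^d),\ |b|\leq1}\bigl|\E^1[b(X^{(\tau)})\cdot Z]\bigr|\leq C\sqrt h .
\end{equation}

Apply \eqref{eq:steer} with the increment $-\tau hZ$. It shows that $X^{(\tau)}$ is also reached from $X$, by a control $a'$ with $\E\int|a'|^2\leq Ch$. Switch $a'$ off when $\int|a'|^2$ reaches $1$; this happens with probability at most $Ch$. Since $\epsilon>0$, Girsanov's theorem absorbs the resulting drift into $B$, by a change of measure of relative entropy at most $Ch/\epsilon$. By Pinsker's inequality, the laws of $(W,Z,X^{(\tau)})$ and $(W,Z,\varphi_{t+h}(X))$ are within $C\sqrt h$ in total variation. They have the same first marginal. Moreover $\E^1[b(\varphi_{t+h}(X))\cdot Z]=0$, because the flow is independent of $(X,Z)$. This proves \eqref{eq:TV}, and hence \eqref{eq:split}.

By \eqref{eq:super} and \eqref{eq:split}, $\langle P,Z\rangle\geq0$ for all such $Z$. Choosing $Z=(\E^1[P|X]-P)/2\ell$ gives $P=\E^1[P|X]=:p(X)$.

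(b) Let $v\in L^2(m;\R^d)$ be orthogonal to $T_m\PM$, so that ${\rm div}(vm)=0$. By the superposition principle \cite[Theorem 8.2.1]{AGS}, there is a random path $\gamma$ with $\dot\gamma_s=v(\gamma_s)$ and $[\gamma_s]=m$ for all $s$. Approximating $v$ in $L^2(m)$ by continuous fields, we see that $\E|\gamma_s-\gamma_0-sv(\gamma_0)|=o(s)$. Hence $V(t,X+sv(X))=V(t,X)+o(s)$, and \eqref{eq:super} gives $\int p\cdot v\,dm\geq0$. Replacing $v$ by $-v$, we conclude that $p\in T_m\PM$.
\end{proof}

\subsection{The equation in terms of the infinitesimal generator}
For $X\in H_t$ with $[X]=m$, set $\mathbb B_h^m:=[\varphi_{t+h}(X)]$. This random measure is the Brownian motion of \cite{CG} when the $\xi_i$ are the coordinate fields and $\epsilon=0$. By It\^o's formula for conditional laws \cite[Vol.~II, Section 4.3]{CD}, the generator of $\mathbb B$ on smooth functions is $\Lap$. The case of an infinite $I$ follows from the finite case by truncation.

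\begin{definition}\label{def:sol}
A continuous function $\tilde U$ on $[0,T]\times\PM$, uniformly $W_1$--Lipschitz in $m$ and with $\tilde U(T,\cdot)=G$, is a $C^1$ solution of \eqref{eq:HJ} if the following hold.
\begin{enumerate}
\item[(i)] For $t<T$, the map $X\mapsto\tilde U(t,[X])$ is Fr\'echet differentiable on $H$. Its gradient $\nabla_w\tilde U(t,[X])(X)$ is continuous from $[0,T)\times H$ to $H$.
\item[(ii)] Locally uniformly on $[0,T)\times\PM$,
\[
\lim_{h\downarrow0}\frac{\E\,\tilde U(t+h,\mathbb B^m_h)-\tilde U(t,m)}h=\frac12\int_\Mb|\nabla_w\tilde U(t,m)|^2dm-F(t,m).
\]
\end{enumerate}
\end{definition}

The differentiability in (i) is equivalent to the intrinsic notion used in \cite{CG}; see \cite{GT}. Every smooth solution is a $C^1$ solution.

\begin{proposition}\label{pr:verif} Let $\epsilon\geq0$ and $\Xi$ be arbitrary.
\begin{enumerate}
\item[(i)] If the value function $U$ satisfies Definition \ref{def:sol} (i), then it is a $C^1$ solution.
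\item[(ii)] If $\tilde U$ is a $C^1$ solution, then $\tilde U=U$, and for every bounded control
\begin{equation}\label{eq:verif}
J(t,X,a)=\tilde U(t,[X])+\frac12\,\E\int_t^T\bigl|a_s+\nabla_w\tilde U(s,m_s)(X_s)\bigr|^2ds.
\end{equation}
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\tilde U$ be Lipschitz and satisfy Definition \ref{def:sol} (i). Its gradient $P(t,X)$ is uniformly continuous on $[0,T']\times H$ for every $T'<T$. Indeed, suppose $\|X_n-X_n'\|\to0$. Subtracting the same $\Z^d$--valued vector from both, we may assume $X_n\in[0,1)^d$. Along a subsequence we may then replace the pairs $(X_n,X_n')$ by pairs with the same laws which converge in $H$. Neither operation changes $\|P(t_n,X_n)-P(t_n',X'_n)\|$, so continuity suffices.

Together with \eqref{eq:short} for $a'=0$, this gives
\begin{equation}\label{eq:onestep}
\E\,\tilde U(t+h,m_{t+h})=\E\,\tilde U(t+h,\mathbb B^{[X]}_h)+\E\int_t^{t+h}P(t,X)\cdot a_s\,ds+o(h),
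\end{equation}
uniformly for $t\leq T'$, $X\in H_t$ and controls with a given bound.

(i) Insert \eqref{eq:onestep} in \eqref{eq:DPP}. Since $|P|\leq\ell\leq K$, the infimum of $\E\int(\frac12|a|^2+P\cdot a)\,ds$ equals $-\frac h2\|P\|^2$. This is Definition \ref{def:sol} (ii).

(ii) Apply \eqref{eq:onestep} and Definition \ref{def:sol} (ii) on each interval of a partition $(t_k)$ of $[t,T']$, conditionally on the past of $W$. Sum over $k$, let the mesh tend to $0$, and then let $T'\to T$. This gives \eqref{eq:verif}, whence $\tilde U\leq U$. The controls defined by $a_s=-P(t_k,X_{t_k})$ on $[t_k,t_{k+1})$, for fine partitions of $[t,T]$, make the integral in \eqref{eq:verif} arbitrarily small. So $\tilde U=U$.
\end{proof}

\begin{theorem}\label{th:C1}
Let $\epsilon>0$ and let $F,G$ satisfy \eqref{eq:data}.
\begin{enumerate}
\item[(i)] If $t<T$ and $m=[X]$, the difference of any two elements of $D^+V(t,X)$ is of the form $p(X)$ with $p\in\cN_m$.
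\item[(ii)] If \eqref{eq:B} holds, then \eqref{eq:HJ} has a unique $C^1$ solution, namely the value function.
\end{enumerate}
\end{theorem}
\begin{proof}
(i) follows from Lemma \ref{le:tangent} and Theorem \ref{th:brackets}.

(ii) By (i), $D^+V(t,X)$ has a single element $p(X)$, where $p$ depends only on $t$ and $[X]$. Let $(t_n,X_n)\to(t,X)$ with $t<T$, and let $P_n\in D^+V(t_n,X_n)$. We show that $P_n\to p(X)$ in $H$.

Since $|P_n|\leq\ell$, any subsequence has a further subsequence along which there are copies $(\tilde X_n,\tilde P_n)$ of $(X_n,P_n)$ converging in $H\times H$ to some $(\tilde X,\tilde P)$. Inequality \eqref{eq:super} passes to the limit, so $\tilde P=p(\tilde X)$. Therefore $(X,P_n)\to(X,p(X))$ in law. For every continuous field $b$ we get $\|P_n-b(X)\|\to\|p-b\|_{L^2(m)}$. Letting $b\to p$ in $L^2(m)$ proves the convergence.

Writing \eqref{eq:super} at $X$ and at $X+Z$, we deduce that $V(t,\cdot)$ is Fr\'echet differentiable, with a gradient which is continuous in $(t,X)$. Proposition \ref{pr:verif} completes the proof.
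\end{proof}

\section{Formation of shocks}\label{sec:shock}
Throughout this section $\epsilon\geq0$. We fix $m_0\in\PM$ such that ${\rm div}(\xi_im_0)\neq0$ for some index, say $i=1$. We assume that there is a smooth function $\Psi$ on $\PM$ with
\begin{equation}\label{eq:Psi}
\Psi(m_0)=0,\quad L\Psi(m_0)=0,\quad L^2\Psi(m_0)=0,\quad\gamma_0:=\Gamma(\Psi,\Psi)(m_0)>0 .
\end{equation}
Then $\nabla_w\Psi[m_0]$ is a nonzero element of $\cN_{m_0}$.

\begin{theorem}\label{th:shock}
There is a smooth function $F$ on $[0,T]\times\PM$ with the following properties. The value function $U$ for the data $F$ and $G=0$ is smooth outside the point $(0,m_0)$, and
\begin{equation}\label{eq:kink}
U(0,m)=-|\Psi(m)|+O\bigl(W_1^2(m,m_0)\bigr).
\end{equation}
In particular, $\pm\nabla_w\Psi[m_0]$ are both supergradients at $(0,m_0)$, and \eqref{eq:HJ} has no $C^1$ solution.
\end{theorem}

We will construct $U$ first and then define $F$ by the equation. The difficulty is to make $F$ smooth at $(0,m_0)$.

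\subsection{The shock surface}
\begin{lemma}\label{le:surface}
There are smooth functions $R(m)\geq0$, $\bar U(m)$ and $\Phi(t,m)$, with $R$ vanishing exactly at $m_0$, such that the following hold. Set
\[
r:=t+R,\qquad\cM:=\partial_t+\Lap-\Gamma(\bar U,\cdot),\qquad\gamma:=\Gamma(\Phi,\Phi).
\]
\begin{enumerate}
\item[(i)] $|\Phi(0,m)-\Psi(m)|+|\bar U(m)|+|L\Phi(0,m)|^2\leq CW_1^2(m,m_0)$.
\item[(ii)] $\cM\Phi$ and all its derivatives are $O(t^n)$ for every $n$.
\item[(iii)] There is $0<r_0<\min\{1,T\}$ such that on $\mathcal O:=\{r<r_0\}$,
\[
L_1\Phi\geq r,\qquad|L\Phi|+|L^2\Phi|\leq Cr^{1/4},\qquad\gamma\geq\gamma_0/2 .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $f\in C^\infty(\Mb)$ such that $y(m):=\int f\,d(m-m_0)$ satisfies $L_1y(m_0)=1$. Set $\Psi_1:=\Psi-yL_1\Psi$. By the Leibniz rule $\Psi_1$ still satisfies \eqref{eq:Psi}, and
\[
L_1\Psi_1=(1-L_1y)L_1\Psi-yL_1^2\Psi .
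\]
The following functions are smooth and vanish at $m_0$:
\begin{gather*}
g_1=1-L_1y,\qquad g_2=L_1\Psi,\qquad g_3=L_1^2\Psi,\\
g_4=|L\Psi_1|^2+|L^2\Psi_1|^2+\sum_{k\in\Z^d}e^{-|k|}|\widehat m(k)-\widehat m_0(k)|^2 .
\end{gather*}
Set $\tilde g_a:=g_a-L_1g_a(m_0)\,y$ and $R:=y^2+\sum_{a=1}^4\tilde g_a^2$. Then $|y|+|g_a|\leq C\sqrt R$. Hence $R$ vanishes only at $m_0$, and
\[
|L_1\Psi_1|\leq CR,\qquad|L\Psi_1|+|L^2\Psi_1|\leq CR^{1/4},\qquad|L(yR)|+|L^2(yR)|\leq C\sqrt R .
\]
Since $L_1\tilde g_a(m_0)=0$, near $m_0$ we have
\[
L_1(yR)=(R+2y^2)L_1y+2y\sum_a\tilde g_aL_1\tilde g_a\geq R/2 .
\]
So for a large constant $c$, the function $\Phi_0:=\Psi_1+c\,yR$ satisfies, near $m_0$,
\begin{equation}\label{eq:Phi0}
L_1\Phi_0\geq R,\qquad|L\Phi_0|+|L^2\Phi_0|\leq CR^{1/4}.
\end{equation}

Set $\bar U:=c'y\Phi_0$ and $\Phi_{n+1}:=-\Lap\Phi_n+\Gamma(\bar U,\Phi_n)$. The functions $y$, $\Phi_0$ and $L_1\Phi_0$ vanish at $m_0$, so
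\[
L_1\Phi_1(m_0)=-L_1\Lap\Phi_0(m_0)+c'\gamma_0 .
\]
We choose $c'$ so that this equals $2$. By Borel's lemma there is a smooth $\Phi$ with $\partial_t^n\Phi(0,\cdot)=\Phi_n$ for all $n$. This gives (ii).

Near $(0,m_0)$ we have $L_1\Phi\geq L_1\Phi_0+t$. By compactness, the sets $\{r<r_0\}$ form a basis of neighborhoods of $(0,m_0)$. Thus (iii) follows from \eqref{eq:Phi0}.

Finally, $\Phi_0-\Psi$ and $\bar U$ are sums of products of two Lipschitz functions vanishing at $m_0$. The map $L\Phi_0$ is Lipschitz with values in $\ell^2$ and vanishes at $m_0$. This gives (i).
\end{proof}

\subsection{The viscous layer}
By Lemma \ref{le:surface} (ii), the functions $\bar U\pm\Phi$ solve \eqref{eq:HJ} with the same $F$, to infinite order at $t=0$. We now join them across $\{\Phi=0\}$. On $\mathcal O^*:=\mathcal O\setminus\{(0,m_0)\}$ set
\[
w:=|L\Phi|^2,\qquad\theta:=\frac{2w}\gamma,\qquad\nu:=r^{1/8},\qquad\lambda:=\frac{\sqrt w}\nu .
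\]
Here $w$ is the viscosity across the surface, $\theta$ is the width of the layer and $\nu$ is the small parameter. By Lemma \ref{le:surface} (iii),
\begin{equation}\label{eq:sizes}
r\leq\sqrt w\leq C\nu^2,\qquad|L^2\Phi|\leq C\nu^2,\qquad\lambda\leq C\nu\leq C .
\end{equation}

\begin{lemma}\label{le:layer}
There is a smooth function $u$ on $\mathcal O^*$ such that $\bigl|u+|\Phi|\bigr|\leq Cw$ and such that
\[
\rho(u):=\cM u-\tfrac12\Gamma(u,u)+\tfrac12\gamma
\]
and all its derivatives are $O(r^n)$ for every $n$.
\end{lemma}
\begin{proof}
(a) \emph{Symbols.} A \emph{letter} is either $L$, which has order $1$, or an elementary derivative, which has order $2$. A \emph{word} $\mathfrak w$ is a composition of letters, and $|\mathfrak w|$ is the sum of their orders. Let $\mu$ be a positive function on $\mathcal O^*$. We write $f\in S(\mu)$ if $f$ is smooth on $\mathcal O^*$ and
\[
|\mathfrak wf|\leq C_{\mathfrak w}\,\mu\lambda^{-|\mathfrak w|}\qquad\text{for every word }\mathfrak w.
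\]
For a function $h(\eta;t,m)$ of an additional variable $\eta\in\R$, we write $h\in\cS(\mu)$ if
\[
|\partial_\eta^n\mathfrak wh|\leq C_{n,\mathfrak w,c}\,e^{-c|\eta|}\mu\lambda^{-|\mathfrak w|}\qquad\text{for all }n,\ \mathfrak w\text{ and }c<2 .
\]
These functions may carry $\ell^2$ indices. They may also depend on auxiliary points $x\in\Mb$, in which case the bounds are required uniformly for each $x$--derivative.

By the Leibniz rule, the weights $\mu$ multiply under products. A letter of order $j$ divides the weight by $\lambda^j$. The operators $\partial_\eta$ and $\eta\partial_\eta$ preserve $\cS(\mu)$. Because $\lambda$ is bounded, globally smooth functions belong to $S(1)$, and integrating an auxiliary point against $m$ preserves the classes. Hence $L_0$, $\Gamma(\bar U,\cdot)$ and $\Gamma(\Phi,\cdot)$ act like letters of order $2$.

We have $L\Phi\in S(\sqrt w)$. Indeed, by \eqref{eq:sizes}, $|L^2\Phi|\leq C\nu=C\sqrt w/\lambda$. For $|\mathfrak w|\geq2$ the function $\mathfrak wL\Phi$ is bounded, while $\sqrt w\lambda^{-2}=\nu^2/\sqrt w$ is bounded below. It follows that $\theta\in S(w)$ and $\theta^{-1}\in S(w^{-1})$.

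(b) \emph{The equation for the profile.} We look for $u$ of the form $v(\Phi;t,m)$, where $v(z;t,m)=\theta\,\psi(z/\theta;t,m)$. Primes denote derivatives in $\eta$. By \eqref{eq:squares}, the chain rule and the identity $w/\theta=\gamma/2$, we have at $\eta=\Phi/\theta$
\begin{equation}\label{eq:res}
\rho(u)=\psi'\,\cM\Phi+\mathcal Q(\psi),\qquad\mathcal Q(\psi):=\frac\gamma2\bigl(\psi''-\psi'^2+1\bigr)+\mathcal E(\psi).
\end{equation}
Here
\[
\mathcal E(\psi):=2\sum_iL_i\Phi\,L_iv_z+\cM v-v_z\Gamma(\Phi,v)-\tfrac12\Gamma(v,v),
\]
where the derivatives in $(t,m)$ are taken at fixed $z$ and the result is expressed in terms of $\eta=z/\theta$. At fixed $z$, a letter $D$ acts on functions of $(\eta;t,m)$ as $D-(D\theta/\theta)\eta\partial_\eta$. By (a), this operator has the same effect on the classes $\cS$ as $D$ itself. In particular,
\[
Dv=(\psi-\eta\psi')D\theta+\theta D\psi,\qquad Dv_z=D\psi'-\eta\psi''\,D\theta/\theta .
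\]

Let $\psi_0(\eta):=-\log(2\cosh\eta)$. It solves $\psi_0''-\psi_0'^2+1=0$. The function $\psi_0'=-\tanh\eta$ is bounded with all its derivatives, and both $\psi_0-\eta\psi_0'$ and $\psi_0''$ belong to $\cS(1)$. Suppose $\psi\in\psi_0+\cS(1)$ and $D$ has order $j$. Then $Dv\in\cS(w\lambda^{-j})$ and $Dv_z\in\cS(\lambda^{-j})$. Since $\sqrt w/\lambda=\nu$, the four terms of $\mathcal E(\psi)$ lie in $\cS(\nu)$, $\cS(\nu^2)$, $\cS(\nu^2)$ and $\cS(\nu^4)$ respectively. They are linear or quadratic in $\psi$, so the same count gives
\begin{equation}\label{eq:gain}
\mathcal E(\psi)\in\cS(\nu),\qquad\mathcal E(\psi+h)-\mathcal E(\psi)\in\cS(\nu^{k+1})\quad\text{if }h\in\cS(\nu^k).
\end{equation}

(c) \emph{Iteration.} For $f\in\cS(\mu)$, the equation $h''+2\tanh(\eta)h'=f$ has a solution $h\in\cS(\mu)$. It is given by
\[
h'(\eta)=\frac1{\cosh^2\eta}\Bigl(\kappa+\int_0^\eta f(s)\cosh^2s\,ds\Bigr),\qquad h(\eta)=\int_{-\infty}^\eta h',
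\]
with $\kappa$ chosen so that $\int_\R h'=0$. Indeed, the map $f\mapsto h$ is linear, commutes with words, and preserves the decay $e^{-c|\eta|}$ for $0<c<2$. The higher $\eta$--derivatives are bounded by means of the equation.

By \eqref{eq:gain}, $\mathcal Q(\psi_0)\in\cS(\nu)$. Suppose that $\psi_{k-1}\in\psi_0+\cS(\nu)$ and $\mathcal Q(\psi_{k-1})\in\cS(\nu^k)$. Let $h_k\in\cS(\nu^k)$ solve
\[
h_k''+2\tanh(\eta)h_k'=-\frac2\gamma\mathcal Q(\psi_{k-1}),
\]
and set $\psi_k:=\psi_{k-1}+h_k$. Then
\[
\mathcal Q(\psi_k)=-\frac\gamma2\Bigl(2(\psi_{k-1}-\psi_0)'h_k'+h_k'^2\Bigr)+\mathcal E(\psi_k)-\mathcal E(\psi_{k-1})\in\cS(\nu^{k+1}).
\]

(d) \emph{Summation.} Let $D^n$ denote a composition of $n$ elementary derivatives. If $h\in\cS(\mu)$ and $D$ is elementary, then $D[h(\Phi/\theta;t,m)]$ is the value at $\eta=\Phi/\theta$ of
\[
Dh-\eta h'\,D\theta/\theta+h'\,D\Phi/\theta\in\cS(\mu/w).
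\]
As $w\geq r^2$, each elementary derivative costs at most a factor $r^{-2}$. Set $u_0:=\theta\psi_0(\Phi/\theta)$ and $u_k:=\theta h_k(\Phi/\theta;t,m)$. Using \eqref{eq:res}, Lemma \ref{le:surface} (ii) and $t\leq r$, we obtain
\begin{equation}\label{eq:crude}
|D^nu_k|+|D^n\rho(u_0+\dots+u_k)|\leq C\,r^{k/8-2n},
\end{equation}
with $C$ depending on $k$ and $D^n$.

Let $\chi$ be a smooth cutoff, equal to $1$ near $0$ and supported in $[0,1)$. Enumerate the countably many types of derivatives $D^n$. We have $|D^n\chi(r/r_k)|\leq Cr^{-n}$ uniformly in $r_k$. So we can choose $r_k\downarrow0$ such that $|\chi(r/r_k)h_k|\leq2^{-k}$ and, for the first $k$ types,
\[
|D^n(\chi(r/r_k)u_k)|\leq2^{-k}r^{(k-1)/8-2n}.
\]
The sum $u:=u_0+\sum_{k\geq1}\chi(r/r_k)u_k$ is locally finite on $\mathcal O^*$. It satisfies $D^n(u-u_0-\dots-u_k)=O(r^{k/8-2n})$ for all $n$ and $k$. By \eqref{eq:crude}, $D^n\rho(u)=O(r^{k/8-2n-4})$ for every $k$. Finally $\bigl|u+|\Phi|\bigr|\leq(1+\log2)\theta\leq Cw$.
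\end{proof}

\begin{proof}[Proof of Theorem \ref{th:shock}]
Set $u(0,m_0):=0$ and $\tilde U:=\chi(2r/r_0)(\bar U+u)$, extended by $0$ outside $\mathcal O$. This function is continuous, it is smooth outside $(0,m_0)$, and it vanishes at $t=T$. Outside $(0,m_0)$ define
\[
F:=-\partial_t\tilde U-\Lap\tilde U+\tfrac12\Gamma(\tilde U,\tilde U).
\]
Near $(0,m_0)$ we have
\[
F=-\Lap\bar U+\tfrac12\Gamma(\bar U,\bar U)+\tfrac12\gamma-\rho(u).
\]
By Lemma \ref{le:layer}, the smooth functions $(1-\chi(r/s))\rho(u)$ converge uniformly, with all their derivatives, as $s\to0$. Hence $F$ extends smoothly to $[0,T]\times\PM$.

For every $t_0>0$, $\tilde U$ is a smooth solution on $[t_0,T]$. By Proposition \ref{pr:verif} (ii) it equals $U$ there. By continuity, $\tilde U=U$ everywhere. Formula \eqref{eq:kink} now follows from Lemma \ref{le:layer} and Lemma \ref{le:surface} (i). A $C^1$ solution would have to equal $U$, so none exists.
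\end{proof}

\subsection{Two equilibria}
Consider the mean field game in which a player controls \eqref{eq:state} and, given a random flow $(m_s)$, pays
\[
\E\int_0^T\Bigl(\tfrac12|a_s|^2+\frac{\delta F}{\delta m}(s,m_s,X_s)\Bigr)ds.
\]
Equilibria are understood in the weak sense (cf. \cite{CDL,CD}). That is, $(X_0,B)$ is independent of $(W,m)$, and $W$, $B$ are Brownian motions for the filtration generated by $(X_0,B,W,m)$. Furthermore, some control which is optimal among those adapted to this filtration produces a state whose conditional law given $(W,m)$ is $m_s$ at each time $s$.

\begin{corollary}\label{co:two}
For the function $F$ of Theorem \ref{th:shock}, the game starting from $m_0$ at time $0$ has two equilibria with different laws.
\end{corollary}
\begin{proof}
Let $\zeta:=\nabla_w\Psi[m_0]$. By \eqref{eq:kink}, the one--sided derivatives of $\tau\mapsto U(0,(\id+\tau\zeta)_\#m_0)$ at $0$ are $\pm\gamma_0$. Fix a sign. The continuity of $U$ and the mean value theorem provide points $(t_n,\mu_n)\to(0,m_0)$, with $t_n>0$, such that $\partial_\zeta U(t_n,\mu_n)\to\pm\gamma_0$.

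Start from $X^n\in H_0$ with $[X^n]=\mu_n$ at time $t_n$, and solve \eqref{eq:state} with the smooth feedback $a_s=-\nabla_wU(s,m^n_s)(X^n_s)$. This control is bounded by $\ell$, and it is optimal by \eqref{eq:verif}. Use the same process $a$ in \eqref{eq:DPP} for the initial data $X^n+\tau\zeta(X^n)$. We get an inequality which is an equality at $\tau=0$. Differentiating at $\tau=0$ gives
\begin{equation}\label{eq:two}
\partial_\zeta U(t_n,\mu_n)=\E\,\partial_\zeta U(s,m^n_s)+O(\sqrt s),
\end{equation}
uniformly in $n$ and $s>t_n$.

Extend the state and the flow by constants to $[0,t_n]$. The coefficients are bounded, so the laws of $(W,B,m^n,X^n_\cdot)$ are tight. The feedback is continuous for $s>0$. Hence a limit point $(W,B,m,X)$ solves the same closed loop equation from $(0,m_0)$. The independence, Brownian and conditional law properties pass to the limit. By \eqref{eq:two}, $\E\,\partial_\zeta U(s,m_s)=\pm\gamma_0+O(\sqrt s)$. The two signs therefore give different laws.

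It remains to check optimality. Differentiating \eqref{eq:HJ} in $m$ shows that $\mathcal V=\frac{\delta U}{\delta m}$ is a smooth solution of the master equation on $(0,T]$, up to a term independent of $x$. Let $a'$ be any control, with state $X'$. By It\^o's formula for $\mathcal V(r,X'_r,m_r)$, its cost on $[s,T]$ exceeds that of the feedback by
\[
\E\bigl[\mathcal V(s,X_s',m_s)-\mathcal V(s,X_s,m_s)\bigr]+\frac12\,\E\int_s^T|a'_r+\nabla_x\mathcal V(r,X_r',m_r)|^2dr .
\]
Since $|\nabla_x\mathcal V|\leq\ell$, the first term tends to $0$ as $s\to0$. So the feedback is optimal.
\end{proof}

\section{Finite traces and translation invariant operators}

\subsection{Finitely many fields}
\begin{theorem}\label{th:finite}
Let $I$ be finite, let $\epsilon\geq0$, and let ${\rm div}(\xi_im_0)\neq0$ for some $i$.
\begin{enumerate}
\item[(i)] If $q\in C^\infty(\Mb)$ and $\nabla q\in\cN_{m_0}\setminus\{0\}$, then \eqref{eq:Psi} holds for some $\Psi$ with $\nabla_w\Psi[m_0]=\nabla q$.
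\item[(ii)] Such a $q$ exists whenever the support of $m_0$ is infinite.
\end{enumerate}
Consequently, for every finite family $\Xi$ and every $T>0$ there is a smooth $F$ for which \eqref{eq:HJ}, with $G=0$, has no $C^1$ solution. The associated game has two equilibria starting from a smooth positive density.
\end{theorem}
\begin{proof}
(i) Set $\Psi_0(m):=\int q\,d(m-m_0)$ and $s_{ij}:=L_iL_j\Psi_0(m_0)$. As $\nabla q\in\cN_{m_0}$, we have $L\Psi_0(m_0)=0$ and $s_{ij}=s_{ji}$. Consider the linear forms $l_i:f\mapsto L_if(m_0)$, and let $(l_a)_{a\in I'}$ be a basis of their span. Choose functions $y_a(m)=\int f_a\,d(m-m_0)$, with $f_a$ smooth, such that $l_b(y_a)=\delta_{ab}$. Then $l_i=\sum_al_i(y_a)\,l_a$. Applying this to $L_j\Psi_0$ and using the symmetry of $s$, we find
\[
s_{ij}=\sum_{a\in I'}l_i(y_a)s_{aj}=\sum_{a,b\in I'}l_i(y_a)\,l_j(y_b)\,s_{ab}.
\]
Hence
\begin{equation}\label{eq:corr}
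\Psi:=\Psi_0-\frac12\sum_{a,b\in I'}s_{ab}\,y_ay_b
\end{equation}
satisfies \eqref{eq:Psi}.

(ii) The smooth gradients span an infinite dimensional subspace of $L^2(m_0;\R^d)$, on which \eqref{eq:N} imposes finitely many linear conditions.

Since some $\xi_i$ is not zero, there is a smooth positive density $m_0$ with ${\rm div}(\xi_im_0)\neq0$. The last assertions follow from Theorem \ref{th:shock} and Corollary \ref{co:two}.
\end{proof}

\begin{remark}
Theorem \ref{th:finite} applies to the operators $\triangle_{w,\epsilon}$ of \cite{CG}. It also applies on the circle to the fields $\cos2\pi kx$ and $\sin2\pi kx$, $k=1,2$, whose Lie algebra contains every trigonometric field.
\end{remark}

\subsection{Translation invariant noise}
Let $A=-A$ be a nonempty subset of $\Z^d$. Let $(c_k)_{k\in A}$ be nonzero numbers which decay faster than any power of $|k|$. Throughout this subsection $\Xi$ consists of the fields
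\[
c_k\cos(2\pi k\cdot x)\,{\bf e}_l,\qquad c_k\sin(2\pi k\cdot x)\,{\bf e}_l,\qquad k\in A,\quad1\leq l\leq d .
\]
The covariance of the noise is $\sum_{k\in A}c_k^2\cos(2\pi k\cdot(x-y))$ times the identity.

\begin{theorem}\label{th:sumset}
Let $\epsilon>0$ and $T>0$. The following are equivalent.
\begin{enumerate}
\item[(i)] The set $A$ satisfies \eqref{eq:sumset}.
\item[(ii)] $\cN_m=\{0\}$ for every $m\in\PM$.
\item[(iii)] Equation \eqref{eq:HJ} has a $C^1$ solution for all $F,G$ satisfying \eqref{eq:data}.
\item[(iv)] Equation \eqref{eq:HJ} has a $C^1$ solution for $G=0$ and every smooth $F$.
\end{enumerate}
If these fail, some smooth potential game has two equilibria with different laws.
\end{theorem}
\begin{proof}
Write $E_k(x)=e^{2\pi ik\cdot x}$. The complex span of $\Xi$ is spanned by the fields $E_a{\bf u}$ with $a\in A$ and ${\bf u}\in\R^d$. We have
\begin{equation}\label{eq:modes}
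[E_a{\bf u},E_b{\bf v}]=2\pi i\,E_{a+b}\bigl((b\cdot{\bf u}){\bf v}-(a\cdot{\bf v}){\bf u}\bigr).
\end{equation}
For ${\bf v}={\bf u}$, the vector in parentheses is $((b-a)\cdot{\bf u}){\bf u}$. When $a\neq b$, these vectors span $\R^d$. So under (i), the span of the fields and their brackets contains the gradient of every trigonometric polynomial. This gives (ii). Theorem \ref{th:C1} shows that (ii) implies (iii), and (iii) contains (iv).

Suppose that (i) fails. If $A=\{0\}$, we apply Theorem \ref{th:finite}. Otherwise let $m_0$ be the Lebesgue measure, so that ${\rm div}(\xi_im_0)\neq0$ for some $i$. Let $k\neq0$ lie outside the right hand side of \eqref{eq:sumset}. Set $q=\cos(2\pi k\cdot x)$, and define $\Psi_0$ and $s_{ij}$ as in the previous proof.

Since $\pm k\notin A$, we have $L\Psi_0(m_0)=0$. The number $s_{ij}=\int\xi_i\cdot\nabla(\xi_j\cdot\nabla q)\,dx$ can be nonzero only if $k/2\in A$ and both fields have frequency $\pm k/2$. Let $I_0$ be the finite, possibly empty, set of indices of the fields with these frequencies. For $a=b$, the vector in \eqref{eq:modes} is orthogonal to $a$. Hence $s_{ij}=s_{ji}$.

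Apply \eqref{eq:corr} to the subfamily $(\xi_i)_{i\in I_0}$. The forms $l_i$, $i\in I_0$, only involve the frequencies $\pm k/2$. We may therefore take each $f_a$ in the span of $\cos(\pi k\cdot x)$ and $\sin(\pi k\cdot x)$. Then $l_i(y_a)=0$ for $i\notin I_0$, and $\Psi$ satisfies \eqref{eq:Psi} for the whole family. By Theorem \ref{th:shock}, (iv) fails. Corollary \ref{co:two} gives the last assertion.
\end{proof}

\begin{remark} The following examples illustrate the criterion.
\begin{enumerate}
\item[(i)] For every $n$, the set $A=\{|k|\geq n\}$ satisfies \eqref{eq:sumset}. No low frequency needs to be forced.
\item[(ii)] For $d=1$ and any positive integers $n_j$, the set $A=\{\pm n_j,\pm(n_j+j)\;|\;j\geq1\}$ satisfies \eqref{eq:sumset}. Thus $A$ may be arbitrarily sparse.
\item[(iii)] For $A=\{k\equiv\pm1\bmod6\}$, the brackets of length at most three span every trigonometric field. Shocks nevertheless form, since $3$ belongs neither to $A$ nor to $A+A$.
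\end{enumerate}
\end{remark}

\end{document}
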